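\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\bbF}{{\mathbb F}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\fra}{\mathfrak{a}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\bs}{\backslash}
\newcommand{\schlichting}{/\!/}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\cart}{\mathsf{c}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Schlichting completions of non-archimedean lattices]{On Schlichting completions of non-archimedean lattices and the Margulis--Zimmer conjecture}
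\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Margulis--Zimmer conjecture on commensurated subgroups for all irreducible lattices, uniform or not, in products of split simple groups of rank at least two over non-archimedean local fields of characteristic different from two. The proof also covers $\SL_n(D)$, $n\ge 3$, in every characteristic, and most quasi-split groups. As an application, we determine the Schlichting completions of these lattices up to compact kernels. If there is only one simple factor, every homomorphism from the lattice to a locally compact group has discrete or relatively compact image.
\end{abstract}

\maketitle

\section{Introduction}

A subgroup $\Lambda$ of a group $\Gamma$ is \emph{commensurated} if $\Lambda\cap\gamma\Lambda\gamma^{-1}$ has finite index in $\Lambda$ for every $\gamma\in\Gamma$. For such a subgroup the place of the quotient group is taken by the Schlichting completion $\Gamma\schlichting\Lambda$, a totally disconnected locally compact group. Bonn and Sauer~\cite{bonn+sauer} showed that the finiteness properties and Euler characteristics of $\Lambda$, $\Gamma$ and $\Gamma\schlichting\Lambda$ are related as in a group extension. A typical example is $\SL_n(\bbZ[1/p])\schlichting\SL_n(\bbZ)\cong\PSL_n(\bbQ_p)$. Does an $S$-arithmetic group have completions other than the evident ones?

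In the late 1970s Margulis and Zimmer conjectured that in higher rank it does not. Let $\mathbf H$ be a simply connected, absolutely almost simple group over a global field~$F$. Let $S$ be a set of places that contains the archimedean ones, and assume that the local ranks of $\mathbf H$ at $S$ add up to at least two. In the formulation of Shalom and Willis~\cite{shalom+willis}, the problem is to show that every commensurated subgroup of an $S$-arithmetic subgroup of $\mathbf H(F)$ is finite or $S'$-arithmetic for some $S'\subset S$. This would sharpen Margulis' normal subgroup theorem. See also~\cite[Problem~7.1]{caprace+monod}.

Venkataramana~\cite{venkataramana} settled the case of arithmetic groups of $\bbQ$-rank at least two. Shalom and Willis~\cite{shalom+willis} treated Chevalley groups over number fields whose group of integral points has higher rank. Recently, the three authors~\cite{svw} proved the conjecture for all non-uniform irreducible lattices in higher rank Lie groups. They also state it for Chevalley groups of rank at least two over function fields when $S$ is a single place. These proofs work with unipotent elements of the lattice. For uniform lattices there are partial results~\cite{fmvl} and results that are conditional on the Greenberg--Shalom hypothesis~\cite{bfmvl}.

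This paper is about lattices in non-archimedean groups. They comprise the $S$-arithmetic groups over function fields and the totally definite ones over number fields, like $\SO_n(\bbZ[1/p])$. To our knowledge, the conjecture was not known for any uniform lattice of this kind.

\begin{definition}\label{def: admissible}
Let $k$ be a non-archimedean local field. We call the following groups \emph{admissible}:
\begin{enumerate}[(a)]
\item $\SL_n(D)$, where $n\ge 3$ and $D$ is a finite-dimensional central division algebra over~$k$;
\item $\mathbf H(k)$, where $\operatorname{char}k\ne 2$ and $\mathbf H$ is simply connected, absolutely almost simple, quasi-split, of $k$-rank at least two, and not of type ${}^2A_{2n}$, ${}^3D_4$ or ${}^6D_4$.
\end{enumerate}
\end{definition}

In particular, (b) includes all split types other than $A_1$. Let $H=H_1\times\dots\times H_m$ be a product of admissible groups. A lattice $\Gamma<H$ is \emph{irreducible} if $\Gamma H_i$ is dense in $H$ for every~$i$. We fix compact open subgroups $K_i<H_i$, and for $I\subset\{1,\dots,m\}$ we set
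\[\Gamma_I=\Gamma\cap\Bigl(\prod_{i\in I}H_i\times\prod_{i\notin I}K_i\Bigr).\]
These subgroups are commensurated. Our main result says that there are no others.

\begin{theorem}\label{thm: main}
Let $\Gamma$ be an irreducible lattice in a product $H_1\times\dots\times H_m$ of admissible groups. Then every commensurated subgroup of $\Gamma$ is commensurable with $\Gamma_I$ for some $I\subset\{1,\dots,m\}$. In particular, if $m=1$, it is finite or of finite index.
\end{theorem}

\begin{corollary}\label{cor: arithmetic}
The Margulis--Zimmer conjecture holds for $\mathbf H$ and $S$ whenever $S$ is finite and $\mathbf H(F_v)$ is compact or admissible for every $v\in S$.
\end{corollary}

For completions we obtain the following.

\begin{corollary}\label{cor: completions}
Let $\Gamma$ be as in Theorem~\ref{thm: main}, and let $\Lambda<\Gamma$ be an infinite commensurated subgroup. Then, modulo a compact normal subgroup, $\Gamma\schlichting\Lambda$ is isomorphic to the quotient of $\prod_{i\notin I}H_i$ by its center for some $I\ne\emptyset$.
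\end{corollary}

The next result is a superrigidity theorem with no assumption on the target.

\begin{theorem}\label{thm: homomorphisms}
Let $\Gamma$ be a lattice in an admissible group. Then every homomorphism from $\Gamma$ to a locally compact Hausdorff group has either relatively compact image, or discrete image and finite kernel.
\end{theorem}

These results are proved in Section~\ref{sec: conformal}. They do not cover factors of rank one or the remaining non-split forms. For the latter, the missing ingredient is the sharp spectral estimate of Lemma~\ref{lem: tempered}.

We outline the proof for $m=1$. Suppose that $\Lambda$ is infinite and of infinite index. The growth of the indices $[\Lambda:\Lambda\cap\gamma\Lambda\gamma^{-1}]$ along random geodesics of the building defines a non-zero seminorm on an apartment (Section~\ref{sec: growth}). A random singular geodesic determines a contraction group in $\Gamma\schlichting\Lambda$. The Haar measures of these groups give rise to a function $\varphi$ on a flag variety of~$H$ (Section~\ref{sec: contraction}). By comparing the seminorm with the decay of matrix coefficients we show that $e^{p\varphi}$ is integrable for an explicit range of exponents~$p$ (Section~\ref{sec: decay}). Each such $e^{p\varphi}$ is the density of a conformal measure for~$\Lambda$. For a suitable singular direction the range of $p$ is so large that the conformal dimension comes arbitrarily close to zero, or drops below it. This is impossible for an unbounded Zariski dense subgroup.

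\section{The Schlichting completion of a lattice}\label{sec: schlichting}

Throughout, $\Gamma$ is an irreducible lattice in a product $H=H_1\times\dots\times H_m$ of admissible groups, and $\Lambda<\Gamma$ is commensurated. Both $H$ and $\Gamma$ have property~(T). We start with some notation and standard facts about~$H$; see~\cite{margulis,tits-local}.

We fix a maximal split torus in each factor. Let $Z<H$ be the centralizer of their product, and let $P,P^-$ be opposite minimal parabolic subgroups containing~$Z$. Let $\fra$ be the real vector space spanned by the cocharacters. There is a homomorphism $\log\colon Z\to\fra$ whose kernel is compact and whose image is a lattice. We normalize it so that $\beta(\log a)=\log|a^\beta|$ for every root $\beta$ and every element $a$ of the split torus. Let $A<Z$ be the subgroup generated by the values of the cocharacters at fixed uniformizers. We identify $A$ with its image in $\fra$, which is a lattice.

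Let $W$ be the Weyl group and $\Delta\subset\fra^*$ the set of simple roots. A linear form on $\fra$ is \emph{dominant} if it is non-negative on the simple coroots. For $\Theta\subset\Delta$ let $\rho_\Theta$ be half the sum, with multiplicities, of the positive roots in the span of~$\Theta$. We write $\rho=\rho_\Delta$ and $\rho_\alpha=\rho_{\{\alpha\}}$. Let $Z^+$ be the set of $z\in Z$ with $\beta(\log z)\ge0$ for all $\beta\in\Delta$. There is a special maximal compact subgroup $K<H$ such that
\begin{equation}\label{eq: decompositions}
H=KP=KP^-=KZ^+K\quad\text{and}\quad z(K\cap P^-)z^{-1}\subset K\ \text{ for } z\in Z^+.
\end{equation}
Let $\mu$ be the Haar probability measure of~$K$. The set $(K\cap P)(K\cap P^-)$ is open in~$K$.

For $\alpha\in\Delta$ let $H_\alpha$ be the group generated by the root groups of $\pm\alpha$. It is isomorphic to $\SL_2(D)$ in case~(a) of Definition~\ref{def: admissible}, and to $\SL_2$ over $k$ or over a quadratic extension of $k$ in case~(b). The subgroup $K_\alpha=K\cap H_\alpha$ is maximal compact in~$H_\alpha$. We fix $z_\alpha\in A\cap H_\alpha$ with $\alpha(z_\alpha)>0$.

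We equip $\Omega=\Gamma\bs H$ with its invariant probability measure and view functions on $\Omega$ as functions on~$H$. Let $(\pi(g)v)(h)=v(hg)$. By irreducibility, no $H_i$ has non-zero invariant vectors in the space $L^2_0(\Omega)$ of functions of mean zero. So every non-trivial element of $A$ acts ergodically on $\Omega$ by the Howe--Moore theorem~\cite{howe+moore}.

The following estimate is essentially known. The argument for case~(a) goes back to Howe.

\begin{lemma}\label{lem: tempered}
Let $\alpha\in\Delta$, and let $\sigma_j$ be the $K_\alpha$-bi-invariant probability measure on $K_\alpha z_\alpha^jK_\alpha$. For every $\varepsilon>0$, the norm of $\pi(\sigma_j)$ on $L^2_0(\Omega)$ is $O(e^{-(1-\varepsilon)j\rho_\alpha(z_\alpha)})$ as $j\to\infty$.
\end{lemma}

\begin{proof}
In the regular representation of $H_\alpha$ the norm of $\sigma_j$ is the value of the Harish-Chandra function at $z_\alpha^j$, which satisfies this bound. So it suffices to show that $L^2_0(\Omega)$ is weakly contained in the regular representation of~$H_\alpha$.

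In case~(a), $H_\alpha$ lies in a subgroup $H_\alpha\ltimes D^2$ of~$H$. By Howe--Moore, $D^2$ has no non-zero invariant vectors. The group $H_\alpha$ acts transitively and with amenable stabilizers on the non-trivial characters of~$D^2$. By Mackey's imprimitivity theorem the representation of $H_\alpha$ is induced from an amenable subgroup, and the claim follows.

In case~(b) we apply the following theorem of Oh~\cite[Theorem~1.1]{oh} to the factor $H_i$ that contains~$H_\alpha$. Let $\Sigma$ be a set of pairwise strongly orthogonal positive roots, and let $v,w$ be $K$-finite vectors in a unitary representation of $H_i$ without non-zero invariant vectors. Then the matrix coefficient of $v$ and $w$ is $O(\exp(-\frac{1-\varepsilon}{2}\sum_{\beta\in\Sigma}\beta(a)))$ for $a$ in the closed positive chamber. We use this for a chamber that contains~$z_\alpha$. If $\alpha$ has multiplicity one, let $\Sigma=\{\alpha\}$. Otherwise $\alpha$ has multiplicity two and is a short root in a system of type $B_n$, $C_n$ or~$F_4$. Then $2\alpha=\beta_1+\beta_2$ for strongly orthogonal long roots with $\beta_1(z_\alpha)=\beta_2(z_\alpha)=\alpha(z_\alpha)$, and we let $\Sigma=\{\beta_1,\beta_2\}$. In both cases $\frac12\sum_{\beta\in\Sigma}\beta(z_\alpha)=\rho_\alpha(z_\alpha)$.

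There is a finite set $E\subset Z\cap H_\alpha$ such that the sets $K_\alpha Ez_\alpha^jK_\alpha$, $j\ge0$, cover $H_\alpha$, and their volumes are $O(e^{2j\rho_\alpha(z_\alpha)})$. Translates of $K$-finite vectors are $K$-finite. Hence the matrix coefficients of $K$-finite vectors lie in $L^{2+\varepsilon}(H_\alpha)$ for all $\varepsilon>0$. This implies the weak containment by~\cite[Theorem~1]{chh}.
\end{proof}

The \emph{Schlichting completion} $G=\Gamma\schlichting\Lambda$ is the closure of the image of $\Gamma$ in $\Sym(\Gamma/\Lambda)$ for the topology of pointwise convergence. It is second countable, totally disconnected and locally compact. The closure $U$ of the image of $\Lambda$ is a compact open subgroup whose preimage in $\Gamma$ is~$\Lambda$~\cite[Section~3]{shalom+willis}. We omit the map $\Gamma\to G$ from the notation. Since $\Gamma$ has finite abelianization, $G$ is unimodular.

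For a compact subgroup $V$ and an open subgroup $V'$ of $G$ we abbreviate
\[[V:V']=[V:V\cap V'].\]
This is the size of the $V$-orbit of the base point in $G/V'$. It is therefore increasing in~$V$. By compactness,
\begin{equation}\label{eq: continuity of index}
[V_n:V']=\Bigl[\bigcap\nolimits_j V_j:V'\Bigr]\quad\text{for large $n$, if $V_1\supset V_2\supset\cdots$ are compact.}
\end{equation}
For compact open subgroups we have $[V:V'']\le[V:V'][V':V'']$. If $C<G$ is a closed subgroup and $V,V'$ are compact open, we set
\[b_C(V,V')=\log[C\cap V':V]-\log[C\cap V:V'].\]
This is the logarithm of the ratio of the volumes of $C\cap V'$ and $C\cap V$ for a Haar measure of~$C$. It is invariant under simultaneous conjugation of $C,V,V'$, and
\begin{equation}\label{eq: busemann}
\begin{gathered}
b_C(V,V'')=b_C(V,V')+b_C(V',V''),\\
-\log[V:V']\le b_C(V,V')\le\log[V':V].
\end{gathered}
\end{equation}

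We now spread the conjugates of $U$ over~$H$. Let $|\cdot|$ be the word length on $H$ for a compact open generating set.

\begin{lemma}\label{lem: metric}
There is a Borel family $(U_h)_{h\in H}$ of conjugates of $U$ with $U_1=U$ and $U_{\gamma h}=\gamma U_h\gamma^{-1}$ for $\gamma\in\Gamma$, which takes finitely many values on each compact set, such that the following holds. The formula $d(h,h')=\log[U_h:U_{h'}]$ defines a $\Gamma$-invariant pseudo-metric on $H$, and there are $R\in L^2(\Omega)$ and $c_0>0$ with
\[d(h,hg)\le R(h)+c_0|g|\qquad\text{for all } g,h\in H.\]
\end{lemma}

\begin{proof}
Let $r(h)=\min_{\gamma\in\Gamma}|\gamma h|$. Choose a $\Gamma$-equivariant Borel map $H\to\Gamma$, $h\mapsto\gamma_h$, with $|\gamma_h^{-1}h|=r(h)$, and set $U_h=\gamma_hU\gamma_h^{-1}$. The function $d$ is symmetric because $G$ is unimodular. By the triangle inequality, $d(h,hg)$ is at most a constant times the word length of $\gamma_h^{-1}\gamma_{hg}$ in~$\Gamma$. Moreover, $|\gamma_h^{-1}\gamma_{hg}|\le 2r(h)+2|g|$. It remains to recall two facts, which are obvious for uniform lattices. The lattice $\Gamma$ is undistorted in~$H$~\cite{lmr}, and $r$ has a finite exponential moment on~$\Omega$~\cite[Section~5]{delasalle}.
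\end{proof}

\section{Growth of indices in the Schlichting completion}\label{sec: growth}

The second part of the next proposition follows a familiar method of deducing positive Lyapunov exponents from a spectral gap; compare~\cite[Section~6]{furman+monod}.

\begin{proposition}\label{prop: seminorm}
There is a $W$-invariant seminorm $\ell$ on $\fra$ such that, for every $a\in A$ and almost every $h\in H$,
\[\ell(a)=\lim_{n\to\infty}\frac1n\,d(h,ha^n)=\lim_{n\to\infty}\frac1n\int_\Omega d(x,xa^n)\,dx.\]
If $\Lambda$ is infinite and of infinite index, then $\ell\ne0$.
\end{proposition}

\begin{proof}
The function $\bar d(g)=\int_\Omega d(x,xg)\,dx$ on $H$ is subadditive, symmetric and bounded on compact sets. So $\lim_n\bar d(g^n)/n$ exists and is invariant under conjugation. On the abelian group $A$ it is subadditive and homogeneous, hence extends to a $W$-invariant seminorm~$\ell$. The almost sure convergence is Kingman's theorem.

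Suppose that $\ell=0$. By the Cartan decomposition, and by expanding elements of $A$ in a basis, we get $\bar d(g)=o(|g|)$. Consider the unitary representation of $\Gamma$ on $L^2(G)$ by conjugation, where $U$ has measure one. The map $h\mapsto 1_{U_h}$ is a unit vector in the induced representation of~$H$. By Jensen's inequality its matrix coefficient at $g$ satisfies
\[\int_\Omega e^{-d(x,xg)}\,dx\ge e^{-\bar d(g)}.\]
So for every compactly supported probability measure $\sigma$ on $H$, the convolution power $\sigma^{*n}$ acts with norm at least $e^{-o(n)}$. Thus $\sigma$ acts with norm one. By property~(T) the induced representation has a non-zero invariant vector. Hence there is a non-zero $v\in L^2(G)$ that is invariant under conjugation by $\Gamma$, and so by~$G$.

The matrix coefficient of $v$ in the left regular representation is a continuous class function on $G$ that vanishes at infinity and is positive at~$1$. Hence $G$ has a compact identity neighborhood that is invariant under conjugation. This neighborhood contains an open subgroup $V<U$ and is covered by finitely many cosets of~$V$. So $[gVg^{-1}:V]$ is bounded for $g\in G$. The preimage of $V$ in $\Gamma$ has finite index in $\Lambda$ and is uniformly commensurable with its conjugates. By the theorem of Schlichting and Bergman--Lenstra~\cite{schlichting,bergman+lenstra}, such a subgroup is commensurable with a normal subgroup. By Margulis' normal subgroup theorem~\cite[Chapter~IV]{margulis}, $\Lambda$ is finite or of finite index.
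\end{proof}

The dual ball
\[B=\{\eta\in\fra^*\mid \eta\le\ell\}\]
is compact, convex, symmetric and $W$-invariant, and $\ell(a)=\max_{\eta\in B}\eta(a)$. For a compact convex set $F\subset\fra^*$ and $a\in\fra$, let $F(a)$ be the face of $F$ on which evaluation at $a$ is maximal. For $\alpha\in\Delta$ let
\[A_\alpha=\{a\in A\mid\alpha(a)=0\text{ and }\beta(a)>0\text{ for all }\beta\in\Delta\setminus\{\alpha\}\}.\]
The next lemma finds a face of $B$ that is parallel to a simple root and short compared to its distance from the origin. For the convex hull of $W\cdot2\rho$ its proof yields $\kappa=1$ and $\chi_*=2(\rho-\rho_\alpha)$. There is no room to spare in this example, which is why the exact exponent in Lemma~\ref{lem: tempered} matters.

\begin{lemma}\label{lem: convex}
Assume that $\ell\ne0$. Then there are $\alpha\in\Delta$, $\kappa\ge0$ and a non-zero dominant $\chi_*\in\fra^*$ with $\chi_*(z_\alpha)=0$ such that the following holds.
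\begin{enumerate}
\item The form $\chi_*-2\kappa(\rho-\rho_\alpha)$ is dominant.
\item Every neighborhood of the segment $\chi_*+[-\kappa,\kappa]\cdot2\rho_\alpha$ contains $B(a)$ for some $a\in A_\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\beta\in\Delta$ choose $a_\beta\in A$ on which $\beta$ is positive and the other simple roots vanish. Let $r=|\Delta|\ge2$. For $0\le j\le r-1$ we construct a set $\Theta_j\subset\Delta$ with $r-j$ elements, and a non-empty compact convex set $B_j$ in the span of $\Theta_j$ that is invariant under the reflections in~$\Theta_j$. We abbreviate $\rho_j=\rho_{\Theta_j}$ and start with $\Theta_0=\Delta$ and $B_0=B$. Given $\Theta_j$ and $B_j$, let
\[\kappa_j=\max\Bigl\{\frac{\eta(a_\beta)}{2\rho_j(a_\beta)}\Bigm|\eta\in B_j,\ \beta\in\Theta_j\Bigr\},\]
and let $\beta_j$ be a root at which the maximum is attained. Averaging over the reflection group shows that $0\in B_j$, so $\kappa_j\ge0$. Further, $\kappa_0>0$ since $B=-B\ne\{0\}$. For $j\le r-2$ set
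\[\Theta_{j+1}=\Theta_j\setminus\{\beta_j\},\qquad B_{j+1}=B_j(a_{\beta_j})-2\kappa_j(\rho_j-\rho_{j+1}).\]
The elements of $B_{j+1}$ vanish on $a_{\beta_j}$, so they lie in the span of~$\Theta_{j+1}$. The reflections in $\Theta_{j+1}$ fix $a_{\beta_j}$ and $\rho_j-\rho_{j+1}$, so they preserve~$B_{j+1}$. For $\eta\in B_{j+1}$ and $\beta\in\Theta_{j+1}$ the definition of $\kappa_j$ gives
\[\eta(a_\beta)+2\kappa_j(\rho_j-\rho_{j+1})(a_\beta)\le2\kappa_j\rho_j(a_\beta).\]
Therefore $\kappa_{j+1}\le\kappa_j$.

Let $\Theta_{r-1}=\{\alpha\}$ and $\kappa=\kappa_{r-1}$. Then $B_{r-1}=[-\kappa,\kappa]\cdot2\rho_\alpha$. Define
\[\chi_*=\sum_{j=0}^{r-2}2\kappa_j(\rho_j-\rho_{j+1})=2\kappa(\rho-\rho_\alpha)+\sum_{j=1}^{r-1}2(\kappa_{j-1}-\kappa_j)(\rho-\rho_j).\]
Each $\rho-\rho_j$ is dominant and vanishes on~$z_\alpha$. Moreover, $\chi_*(a_{\beta_0})=2\kappa_0\rho(a_{\beta_0})>0$. This proves all claims except~(2).

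Let $F_0=B$ and $F_{j+1}=F_j(a_{\beta_j})$. Then $F_j$ is a translate of $B_j$, and $F_{r-1}$ is the segment in~(2). Let $O$ be an open neighborhood of it. By descending induction on $j\le r-2$ we find a combination $x_j$ of $a_{\beta_j},\dots,a_{\beta_{r-2}}$ with positive rational coefficients such that $F_j(x_j)\subset O$. We start with $x_{r-2}=a_{\beta_{r-2}}$. Suppose that $x_{j+1}$ has been found. Let $t>0$, $\eta_t\in F_j(a_{\beta_j}+tx_{j+1})$ and $\eta\in F_{j+1}$. Since $\eta_t(a_{\beta_j})\le\eta(a_{\beta_j})$, we have $\eta_t(x_{j+1})\ge\eta(x_{j+1})$. So every limit point of such $\eta_t$ for $t\to0$ lies in $F_{j+1}(x_{j+1})\subset O$. Hence $x_j=a_{\beta_j}+tx_{j+1}$ works for small rational~$t$. Finally, a positive multiple of $x_0$ lies in~$A_\alpha$.
\end{proof}

\section{Contraction groups in the Schlichting completion}\label{sec: contraction}

Baumgartner and Willis~\cite{baumgartner+willis} showed that the scale of an automorphism can be read off from the Haar measure of the closure of a contraction group. We need a version for random products. The two halves of the proof are analogs of the two tidiness conditions of Willis~\cite{willis}.

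\begin{lemma}\label{lem: random scale}
Let $T$ be an ergodic measure-preserving transformation of a probability space~$Y$. Let $V_n(y)$, $n\ge0$, be compact open subgroups of $G$ that depend measurably on $y\in Y$. Assume that for each $y$ there is $g\in G$ with $V_n(Ty)=gV_{n+1}(y)g^{-1}$ for all $n$, and that $\log[V_0:V_1]$ and $\log[V_1:V_0]$ are integrable. Let $C=C(y)$ be the closure of $\bigcup_n\bigcap_{j\ge n}V_j(y)$. Then, almost surely,
\[\lim_{n\to\infty}\frac1n\,b_C(V_0,V_n)=\lim_{n\to\infty}\frac1n\log[V_n:V_0].\]
\end{lemma}

\begin{proof}
Write $V_{i,j}=\bigcap_{i\le n\le j}V_n$, where $j=\infty$ is allowed, and $C_n=C\cap V_n$. A compact open set meets $C$ if and only if, for some $i$, it meets $V_{i,j}$ for all finite $j\ge i$. So all indices below are measurable. By the theorems of Birkhoff and Kingman both limits exist and equal the limits of the corresponding integrals. In view of~\eqref{eq: busemann} it suffices to show that
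\begin{equation}\label{eq: two estimates}
\int\log[C_0:V_n]=o(n)\quad\text{and}\quad\int\log[C_n:V_0]\ge\int\log[V_n:V_0]-o(n).
\end{equation}

The subgroup $C_0\cap V_1$ has finitely many cosets in $C_0$, and they are open in~$C$. So there is a least integer $t=t(y)\ge0$ such that each of them meets $V_{t,\infty}$. For $i<n$ we always have
\[[C_i:V_n]\le[C_i:V_{i+1}]\,[C_i\cap V_{i+1}:V_n]\le[V_i:V_{i+1}]\,[C_{i+1}:V_n].\]
If $t(T^iy)\le n-i$, then $C_i=(C_i\cap V_{i+1})(C_i\cap V_n)$, and we get the better bound
\[[C_i:V_n]=[C_i\cap V_{i+1}:V_n]\le[C_{i+1}:V_n].\]
Combining these inequalities for $i=0,\dots,n-1$ yields
\[\int\log[C_0:V_n]\le\sum_{j=1}^n\int_{\{t>j\}}\log[V_0:V_1]=o(n).\]

For the second estimate we compare the factorizations
\begin{align*}
[V_{n,\infty}:V_{0,n}]&=[V_{n,\infty}:V_0]\,[V_{n,\infty}\cap V_0:V_{0,n}],\\
[V_n:V_{0,n}]&=[V_n:V_0]\,[V_n\cap V_0:V_{0,n}].
\end{align*}
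Since $V_{n,\infty}\subset C_n\subset V_n$, they imply that
\[\frac{[C_n:V_0]}{[V_n:V_0]}\ge\frac{[V_{n,\infty}:V_0]}{[V_n:V_0]}\ge\frac{[V_{n,\infty}:V_{0,n}]}{[V_n:V_{0,n}]}=\prod_{i=0}^{n-1}\frac{[V_{i+1,\infty}:V_i]}{[V_{i+1,n}:V_i]}.\]
The logarithm of the product has integral $\sum_{j=1}^n(e_\infty-e_j)$, where $e_j=\int\log[V_{1,j}:V_0]$. By~\eqref{eq: continuity of index} and dominated convergence, $e_j\to e_\infty$. This proves~\eqref{eq: two estimates}.
\end{proof}

From now on we fix $\alpha\in\Delta$. Let $Q$ be the parabolic subgroup generated by $P$ and~$H_\alpha$. We have $Q=MN$, where $M=ZH_\alpha$ and $N$ is the unipotent radical. Every $a\in A_\alpha$ centralizes $M$, and $a^{-n}ua^n\to1$ as $n\to\infty$ for $u\in N$.

Let $X(Q)$ be the space of continuous homomorphisms $Q\to\bbR$. They vanish on compact subgroups, hence on $N$ and $H_\alpha$, which are generated by compact subgroups. By restriction to $Z$ we regard $X(Q)$ as a linear subspace of~$\fra^*$. It contains the logarithm $\delta=2(\rho-\rho_\alpha)$ of the modulus of the action of $Q$ on~$N$.

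As in Margulis' proof of superrigidity, we now exploit that an object which is canonically attached to the dynamics of $a$ is invariant under the centralizer of~$a$.

\begin{proposition}\label{prop: function}
For every $a\in A_\alpha$ there are $\chi\in X(Q)\cap B(a)$ and measurable functions $f\colon\Omega\to\bbR$ and $\varphi\colon H\to\bbR$ such that
\begin{enumerate}
\item $\varphi(hq)=\varphi(h)-\chi(q)$ for all $h\in H$ and $q\in Q$;
\item $\varphi(\lambda h)=\varphi(h)$ for all $\lambda\in\Lambda$ and almost all $h\in H$;
\item $|\varphi(h)-f(h)|\le d(1,h)$ for almost all $h\in H$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $L\subset H$ be a compact open set containing $1$. For $h\in H$ the group $V_L(h)=\bigcap_{g\in L}U_{hg}$ is compact and open. Let $C_L(h)$ be the closure of the group of all elements of $G$ that lie in $V_L(ha^n)$ for all but finitely many of those $n\ge0$ with $ha^n\in\Gamma L$. This group decreases as $L$ increases. It satisfies $C_L(ha)=C_L(h)$ and $C_L(\gamma h)=\gamma C_L(h)\gamma^{-1}$ for $\gamma\in\Gamma$. We define the \emph{contraction group}
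\[C(h)=\bigcap\nolimits_LC_L(h).\]

We claim that $C(hq)=C(h)$ for $q\in Q$. The elements $a^{-n}q^{\pm1}a^n$, $n\ge0$, lie in a compact open set $L_q$ containing~$1$. Let $L'=L_qLL_q$. Then $V_{L'}(ha^n)\subset V_L(hqa^n)$, and $hqa^n\in\Gamma L$ implies $ha^n\in\Gamma L'$. Hence $C_{L'}(h)\subset C_L(hq)$. So $C(h)\subset C(hq)$, and the claim follows by symmetry.

Next we show that
\begin{equation}\label{eq: drift}
\int_\Omega b_{C(x)}(U_x,U_{xa})\,dx=\ell(a).
\end{equation}
By~\eqref{eq: continuity of index}, \eqref{eq: busemann} and dominated convergence it is enough to prove this for $C_L$ in place of~$C$. Let $T$ be the first return map of $a$ to $Y=\Gamma\bs\Gamma L$, which is ergodic. We choose representatives $h$ for the points of $Y$ measurably, and let $0=n_0<n_1<\cdots$ be the return times of~$\Gamma h$. Set $V_i=V_L(ha^{n_i})$. The index of $V_i$ in $U_{ha^{n_i}}$ is bounded in terms of $L$, since $U_g$ takes finitely many values for $g\in LL$. By Kac's formula and the triangle inequality, the integral of $d(h,ha^{n_1})$ over $Y$ is at most $\int_\Omega d(x,xa)\,dx$. So Lemma~\ref{lem: random scale} applies, and it shows that almost surely
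\[b_{C_L(h)}(U_h,U_{ha^n})=d(h,ha^n)+o(n)=n\ell(a)+o(n)\]
as $n$ runs through the return times. The left-hand side is a Birkhoff sum of the integrable function $b_{C_L(x)}(U_x,U_{xa})$ on~$\Omega$. This proves~\eqref{eq: drift}.

For $q\in Q$ let $u_q(h)=b_{C(h)}(U_h,U_{hq})$. By~\eqref{eq: busemann} and Lemma~\ref{lem: metric} we have $|u_q(h)|\le d(h,hq)$ and $u_q\in L^2(\Omega)$. The $Q$-invariance of $C$ gives $u_{qq'}=u_q+\pi(q)u_{q'}$. Being a measurable cocycle, $q\mapsto u_q$ is continuous. So $\chi(q)=\int_\Omega u_q$ defines an element of~$X(Q)$. For $a'\in A$ we have $n\chi(a')\le\int_\Omega d(x,xa'^n)\,dx$, so $\chi\le\ell$. Together with~\eqref{eq: drift} this means that $\chi\in B(a)$.

The formula $q\cdot v=\pi(q)v-u_q+\chi(q)$ defines a continuous affine isometric action of $Q$ on the real-valued functions in $L^2_0(\Omega)$. We show that it has a fixed point. By Lemma~\ref{lem: tempered} the map $v\mapsto\int g\cdot v\,d\sigma_j(g)$ is a strict contraction for some~$j$. Its fixed point $f$ is fixed by $a$, because $a$ centralizes~$H_\alpha$. By ergodicity, $f$ is the only fixed point of~$a$. So it is fixed by~$M$. For $g\in N$, Mautner's argument gives $\|g\cdot f-f\|=\|a^{-n}ga^n\cdot f-f\|\to0$. Thus $f$ is fixed by $Q$, that is,
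\[f(hq)=f(h)+u_q(h)-\chi(q)\]
for every $q\in Q$ and almost every~$h$.

Finally, let
\[\varphi(h)=f(h)+b_{C(h)}(U_h,U).\]
Property~(2) holds because $\Lambda$ normalizes $U$, and~(3) follows from~\eqref{eq: busemann}. By the equation for $f$ and~\eqref{eq: busemann}, property~(1) holds for every $q$ and almost every~$h$. By Fubini's theorem it holds everywhere after changing $\varphi$ on a null set.
\end{proof}

\section{Growth of indices vs.\ decay of matrix coefficients}\label{sec: decay}

For $a\in A_\alpha$ we measure the width of the face $B(a)$ in the direction of $\alpha$ by
\[\kappa(a)=\max_{\eta\in B(a)}\frac{\eta(z_\alpha)}{2\rho_\alpha(z_\alpha)}.\]
This number is non-negative since $B(a)$ is invariant under the reflection in~$\alpha$.

The following proposition is the key step. Its proof plays two facts against each other. Large values of $f$ can decrease only slowly along a random ray close to the direction of~$a^{-1}$, at a speed governed by~$\kappa(a)$. On the other hand, such a ray equidistributes quickly, at a speed governed by Lemma~\ref{lem: tempered}.

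\begin{proposition}\label{prop: moments}
Let $a$ and $\varphi$ be as in Proposition~\ref{prop: function}. If $p>0$ and $p\kappa(a)<1$, then $\int_Ke^{p\varphi}\,d\mu<\infty$.
\end{proposition}

\begin{proof}
As $n\to\infty$, the difference $\ell(a^nz_\alpha)-n\ell(a)$ tends to the one-sided derivative of $\ell$ at $a$ in the direction~$z_\alpha$. Since $\ell$ is the support function of $B$, this derivative is $\max_{\eta\in B(a)}\eta(z_\alpha)=2\kappa(a)\rho_\alpha(z_\alpha)$. So we can fix $n$ and $c>0$ such that $b=a^nz_\alpha$ lies in $Z^+$ and
\begin{equation}\label{eq: choice of c}
\ell(b)-n\ell(a)<c<2\rho_\alpha(z_\alpha)/p.
\end{equation}
We also fix $t\in\bbR$ such that $\{f>t\}\subset\Omega$ has measure at most $1/16$. For $j\ge1$ let
\begin{align*}
E_j&=\{k\in K\mid\varphi(k)>t+cj\},\\
Y_j&=\{k\in K\mid d(1,kb^{-j}k')\le j(n\ell(a)+c)\text{ for all }k'\in K\}.
\end{align*}
We have to bound $\mu(E_j)$, and we may assume that it is positive.

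By Lemma~\ref{lem: metric},
\[d(1,kb^{-j}k')\le d(k,kb^{-j})+R(kb^{-j})+O(1)\]
uniformly in $k,k'\in K$. The first term on the right is $j\ell(b)+o(j)$ for almost every $k$ by Proposition~\ref{prop: seminorm}. The second term is bounded in $L^2(K)$ independently of $j$, because the image of $\mu$ in $\Omega$ has bounded density. So $\mu(Y_j)\to1$ by~\eqref{eq: choice of c}.

Although $E_j$ may be very small, $Y_j$ still occupies most of it. Indeed, $E_j$ is right-invariant under $K\cap Q$ by Proposition~\ref{prop: function}(1), whereas $Y_j$ is right-invariant under $K\cap P^-$ by~\eqref{eq: decompositions}. The orbit of the base point of $K/(K\cap P^-)$ under $K\cap P$ is open. Let $\theta>0$ be its measure. The Haar probability measure of $K\cap P$ projects to the normalized measure on this orbit. Hence, for every $k\in K$, the set of $g\in K\cap P$ with $kg\notin Y_j$ has measure at most $\theta^{-1}\mu(K\setminus Y_j)$. Integration over $k\in E_j$ shows that, for all large $j$,
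\begin{equation}\label{eq: half}
\mu(E_j\setminus Y_j)\le\theta^{-1}\mu(K\setminus Y_j)\,\mu(E_j)\le\tfrac12\mu(E_j).
\end{equation}

Choose $k\in E_j$ and $k'\in K_\alpha$ independently and uniformly at random, and let $h=kb^{-j}k'$. The law of $h$ is absolutely continuous. Since $\chi$ vanishes on $H_\alpha$ and $\chi(a)=\ell(a)$, we have $\varphi(h)=\varphi(k)+jn\ell(a)$. If $k\in Y_j$, then Proposition~\ref{prop: function}(3) gives, almost surely,
\[f(h)\ge\varphi(h)-d(1,h)\ge\varphi(k)-cj>t.\]
By~\eqref{eq: half} this happens with probability at least~$1/2$. Let $w$ be the density of the law of $\Gamma h$ on~$\Omega$. The Cauchy--Schwarz inequality yields
\[\tfrac12\le\int_{\{f>t\}}w\le\tfrac14\|w\|_2,\]
and so $\|w-1\|_2\ge1$.

Let $v$ be the density of the law of~$\Gamma k$. It has integral one and is bounded by a constant times $\mu(E_j)^{-1}$. So $\|v-1\|_2^2\le\|v\|_2^2=O(\mu(E_j)^{-1})$. Since $v$ is $K_\alpha$-invariant and $a$ centralizes $H_\alpha$,
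\[w=\int_{K_\alpha}\pi(k'^{-1}b^j)v\,dk'=\pi(a^{nj})\pi(\sigma_j)v.\]
Therefore $\|\pi(\sigma_j)(v-1)\|_2\ge1$. By Lemma~\ref{lem: tempered} we conclude that
\[\mu(E_j)=O\bigl(e^{-2(1-\varepsilon)j\rho_\alpha(z_\alpha)}\bigr)\]
for every $\varepsilon>0$. By~\eqref{eq: choice of c} the series $\sum_je^{pcj}\mu(E_j)$ converges, which proves the proposition.
\end{proof}

\section{Conformal measures of the commensurated subgroup}\label{sec: conformal}

For $g\in KzK$ with $z\in Z^+$ let $\cart(g)=\log z$ be the Cartan projection, and let $J(g)=\lim_n\cart(g^n)/n$ be the Jordan projection. Suppose that $\varrho$ is an absolutely irreducible algebraic representation of $H_i$ over its local field, with highest weight $\eta\in\fra^*$. Then $\log\|\varrho(g)\|-\eta(\cart(g))$ is bounded, and $\eta(J(g))$ is the logarithm of the spectral radius of~$\varrho(g)$. Every proper parabolic subgroup of $H_i$ fixes a line in some non-trivial representation of this kind~\cite{tits-rep}. The next lemma consists of classical arguments of Tits and Furstenberg.

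\begin{lemma}\label{lem: Zariski dense}
Assume that the projection of $\Lambda$ to each $H_i$ is unbounded. Then the following holds.
\begin{enumerate}
\item For every non-zero dominant $\tau\in\fra^*$ there is $\lambda\in\Lambda$ with $\tau(J(\lambda))>0$.
\item There is no $\Lambda$-invariant probability measure on $H/Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $i$, and let $\Lambda_i$ be the projection of $\Lambda$ to~$H_i$. The identity component of the Zariski closure of $\Lambda_i$ is non-trivial. It is normalized by the projection of $\Gamma$, which is Zariski dense by the Borel density theorem~\cite[Section~II.4]{margulis}. So $\Lambda_i$ and all its subgroups of finite index are Zariski dense.

The parabolic subgroup $Q\cap H_i$ is proper since $H_i$ has rank at least two. Let $\varrho\colon H_i\to\SL(V)$ be a non-trivial absolutely irreducible representation in which it fixes a line. In an irreducible root system, a non-zero dominant form is positive on all non-zero vectors of the closed positive chamber. In particular, $\varrho(\Lambda_i)$ is unbounded.

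By Burnside's theorem $\varrho(\Lambda_i)$ contains a basis of $\End(V)$. As the trace form is non-degenerate, the traces of the elements of $\varrho(\Lambda_i)$ must be unbounded. So some $\lambda\in\Lambda$ acts on $V$ with spectral radius greater than one, and the $i$-th component of $J(\lambda)$ is non-zero. Choosing $i$ such that the $i$-th component of $\tau$ is non-zero proves~(1).

An invariant probability measure on $H/Q$ yields one on the projective space of~$V$. By Furstenberg's lemma~\cite[Section~3.2]{zimmer}, an unbounded subgroup of $\SL(V)$ that preserves such a measure has a subgroup of finite index that preserves a proper non-zero subspace. This contradicts Zariski density and proves~(2).
\end{proof}

We denote the image of $\mu$ on $H/Q=K/(K\cap Q)$ again by~$\mu$. For $\tau\in X(Q)$, $g\in H$ and $k\in K$ we set $\tau(g,kQ)=\tau(q)$, where $q\in Q$ is such that $gk\in Kq$. This is well defined and continuous in all three variables. The standard formula for the Jacobian reads
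\begin{equation}\label{eq: Jacobian}
\mu(gE)=\int_Ee^{-\delta(g,\xi)}\,d\mu(\xi)\qquad\text{for measurable }E\subset H/Q.
\end{equation}

\begin{definition}
A probability measure $\nu$ on $H/Q$ is \emph{$\tau$-conformal} if
\[\nu(\lambda E)=\int_Ee^{\tau(\lambda,\xi)}\,d\nu(\xi)\]
for all $\lambda\in\Lambda$ and all measurable $E\subset H/Q$. Let $\calT\subset X(Q)$ be the closure of the set of all $\tau$ that admit a $\tau$-conformal probability measure equivalent to~$\mu$.
\end{definition}

\begin{lemma}\label{lem: obstruction}
Assume that the projection of $\Lambda$ to each $H_i$ is unbounded, and let $\tau\in\calT$. Then $\tau(J(\lambda))\le0$ for all $\lambda\in\Lambda$, and $\tau$ is not dominant.
\end{lemma}

\begin{proof}
The first assertion is a closed condition on~$\tau$. So we may assume that there is a $\tau$-conformal probability measure $\nu$ equivalent to~$\mu$. Write $\lambda\in\Lambda$ as $k_1zk_2$ with $k_1,k_2\in K$ and $z\in Z^+$. For $k\in k_2^{-1}(K\cap P^-)$ we have $\lambda k\in Kz$ by~\eqref{eq: decompositions}. Hence $\tau(\lambda,\xi)=\tau(\cart(\lambda))$ on a set of points $\xi$ whose $\mu$-measure is positive and independent of~$\lambda$. By equivalence, its $\nu$-measure is bounded below independently of~$\lambda$. Since $\int e^{\tau(\lambda,\xi)}d\nu(\xi)=1$, the function $\tau\circ\cart$ is bounded above on~$\Lambda$. So $\tau(J(\lambda))\le0$.

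If $\tau\in\calT$ is dominant, then $\tau=0$ by Lemma~\ref{lem: Zariski dense}(1). In that case there are $\tau_n$-conformal probability measures $\nu_n$ with $\tau_n\to0$. For each $\lambda\in\Lambda$ the functions $\tau_n(\lambda,\cdot)$ tend to zero uniformly. So a weak limit point of $(\nu_n)$ is $\Lambda$-invariant, which contradicts Lemma~\ref{lem: Zariski dense}(2).
\end{proof}

\begin{lemma}\label{lem: existence}
Let $a$ and $\chi$ be as in Proposition~\ref{prop: function}. If $p>0$ and $p\kappa(a)<1$, then $p\chi-\delta\in\calT$.
\end{lemma}

\begin{proof}
The restriction of $\varphi$ to $K$ descends to a function $\psi$ on $H/Q$. Let $\lambda\in\Lambda$ and $\lambda k=k'q$ with $k,k'\in K$ and $q\in Q$. By Proposition~\ref{prop: function} we have $\varphi(k)=\varphi(\lambda k)=\varphi(k')-\chi(q)$ for almost every~$k$. In other words,
\[\psi(\lambda\xi)=\psi(\xi)+\chi(\lambda,\xi)\]
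almost everywhere. The measure $e^{p\psi}\mu$ is finite by Proposition~\ref{prop: moments}. By~\eqref{eq: Jacobian} its normalization is $(p\chi-\delta)$-conformal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
Let $\Lambda<\Gamma$ be commensurated, and let $I$ be the set of those $i$ for which the projection of $\Lambda$ to $H_i$ is unbounded. Then $\Lambda\cap\Gamma_I$ has finite index in $\Lambda$, and we have to show that it has finite index in~$\Gamma_I$. This is clear if $I=\emptyset$, since $\Gamma_\emptyset$ is finite. Otherwise $\Gamma_I$ projects with finite kernel onto an irreducible lattice in $\prod_{i\in I}H_i$, which commensurates the image of $\Lambda\cap\Gamma_I$. So we may assume that $I=\{1,\dots,m\}$.

Suppose that $\Lambda$ has infinite index. Then $\ell\ne0$ by Proposition~\ref{prop: seminorm}. Let $\alpha$, $\kappa$ and $\chi_*$ be given by Lemma~\ref{lem: convex}. We choose $a_n\in A_\alpha$ such that $B(a_n)$ lies in the $1/n$-neighborhood of the segment $\chi_*+[-\kappa,\kappa]\cdot2\rho_\alpha$. Then $\limsup_n\kappa(a_n)\le\kappa$. Let $\chi_n\in X(Q)\cap B(a_n)$ be given by Proposition~\ref{prop: function}. The forms $\chi_n$ vanish on $z_\alpha$, and $\chi_*$ is the only point of the segment with this property. So $\chi_n\to\chi_*$. Since $\calT$ is closed, Lemma~\ref{lem: existence} implies that
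\[p\chi_*-\delta\in\calT\qquad\text{for all $p>0$ with $p\kappa<1$.}\]

If $\kappa>0$, it follows that $\kappa^{-1}\chi_*-\delta\in\calT$. This form is dominant by Lemma~\ref{lem: convex}(1), which contradicts Lemma~\ref{lem: obstruction}. If $\kappa=0$, then Lemma~\ref{lem: obstruction} gives $p\chi_*(J(\lambda))\le\delta(J(\lambda))$ for all $p>0$ and $\lambda\in\Lambda$. Hence $\chi_*(J(\lambda))\le0$ for all $\lambda\in\Lambda$, which contradicts Lemma~\ref{lem: Zariski dense}(1).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: arithmetic}]
Let $S_0$ be the set of $v\in S$ for which $\mathbf H(F_v)$ is not compact. An $S$-arithmetic subgroup $\Gamma$ embeds as a lattice in $\prod_{v\in S_0}\mathbf H(F_v)$, and it is irreducible by strong approximation~\cite[Sections~I.3 and~II.6]{margulis}. For $\emptyset\ne I\subset S_0$ the group $\Gamma_I$ is $S'$-arithmetic with $S'=I\cup(S\setminus S_0)$. So Theorem~\ref{thm: main} applies.
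\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: completions}]
By Theorem~\ref{thm: main}, $\Lambda$ is commensurable with $\Gamma_I$ for some $I\ne\emptyset$. Let $H'=\prod_{i\notin I}H_i$, and let $T$ be the closure of the diagonal image of $\Gamma$ in $G\times H'$. The preimages in $T$ of $U$ and of $\prod_{i\notin I}K_i$ are the closures of the images of $\Lambda$ and of $\Gamma_I$, respectively. Both are compact. So the projections from $T$ to $G$ and to $H'$ are proper. They have dense image, hence are quotient maps with compact kernel. Every compact normal subgroup of $H'$ lies in its finite center. So the map from $T$ onto the quotient of $H'$ by its center factors through~$G$, with compact kernel.
\end{proof}

The passage from commensurated subgroups to arbitrary locally compact targets is the one in~\cite{svw}.

\begin{proof}[Proof of Theorem~\ref{thm: homomorphisms}]
Let $T$ be the closure of the image and $T^0$ its identity component. Let $V<T$ be the preimage of a compact open subgroup of $T/T^0$. The preimage $\Lambda$ of $V$ in $\Gamma$ is commensurated and has dense image in~$V$. If $\Lambda$ is finite, then $T$ is discrete and the kernel is finite.

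Otherwise $\Lambda$ has finite index by Theorem~\ref{thm: main}, so $T/T^0$ is compact. We show that $T$ is compact. By the Gleason--Yamabe theorem we may assume, after dividing by a compact normal subgroup and passing to subgroups of finite index, that $T$ is a connected Lie group. Suppose that $T$ has a non-compact simple quotient with trivial center. By Margulis' superrigidity theorem~\cite[Chapter~VII]{margulis} the map from $\Gamma$ to this quotient extends continuously to~$H$. This is impossible, since a continuous homomorphism from $H$ to a Lie group has open kernel and is therefore trivial. So $T$ is amenable. It inherits property~(T) from $\Gamma$, hence is compact.
\end{proof}

\begin{example}[Sums of squares]
Let $n\ge5$, and let $N>1$ be odd. The spin group of the form $x_1^2+\dots+x_n^2$ is compact over $\bbR$ and admissible over $\bbQ_p$ for every odd prime~$p$. Its $S$-arithmetic subgroups map with finite kernel onto $S$-arithmetic subgroups of~$\SO_n$. By Corollary~\ref{cor: arithmetic}, every commensurated subgroup of $\SO_n(\bbZ[1/N])$ is commensurable with $\SO_n(\bbZ[1/N'])$ for a divisor $N'$ of~$N$. Vertex stabilizers of actions on connected locally finite graphs are commensurated. So every action of $\SO_n(\bbZ[1/p])$ on such a graph has finite orbits or finite vertex stabilizers.
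\end{example}

\begin{example}[Function fields]
Let $n\ge3$, and let $q$ be any prime power. A lattice in $\PGL_n(\bbF_q(\!(t)\!))$ has finite abelianization, so a subgroup of finite index lifts to a lattice in $\SL_n(\bbF_q(\!(t)\!))$. Hence its commensurated subgroups are finite or of finite index. This applies to the uniform lattices of Cartwright and Steger~\cite{cartwright+steger}, which act simply transitively on the vertices of the building. The group $\SL_n(\bbF_q[t,t^{-1}])$ has exactly four commensurated subgroups up to commensurability: the trivial group, $\SL_n(\bbF_q[t])$, $\SL_n(\bbF_q[t^{-1}])$ and the whole group.
\end{example}

\end{document}
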